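\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\from}{\colon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ad}{ad}

\title[H\"older rigidity]{H\"older rigidity of sub-Riemannian manifolds with constant tangent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be a quaternionic or octonionic Heisenberg group of Hausdorff dimension $Q$, and let $M$ be a sub-Riemannian manifold with tangent $G$ at every point. We prove that every injective $\alpha$--H\"older map from $M$ to $G$ with $\alpha>1-1/Q$ is a smooth contact embedding. This extends Pansu's rigidity theorem to H\"older maps and shows that Reifenberg's theorem fails for Carnot tangents. It also implies that sublinear bilipschitz equivalences of quaternionic hyperbolic spaces and of the Cayley plane are sublinearly close to isometries. For generic step-two Carnot groups in a large range of dimensions, we prove that bi-H\"older homeomorphisms with exponent greater than $3/4$ are smooth, so such maps exist only between isomorphic groups.
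\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We say that an equiregular sub-Riemannian manifold $M$ has \emph{constant tangent} $G$ if its nilpotentization at every point is isomorphic to the Carnot group $G$. It is \emph{flat} if it is locally diffeomorphic to $G$ by \emph{contact} maps, that is, maps that preserve the horizontal distributions. H\"older conditions will always refer to Carnot--Carath\'eodory metrics.

Le Donne and Young \cite{LDY} proved that a manifold with constant tangent $G$ is covered, up to a null set, by bilipschitz images of subsets of $G$. The subsets they use are Cantor sets, and by \cite{LOW} they cannot in general be taken open. It is then natural to keep the open sets and ask for H\"older maps with exponent close to $1$. This is an instance of Gromov's H\"older equivalence problem \cite{Gromov}, and the Euclidean case suggests that such maps should exist. Indeed, the Reifenberg theorem of Cheeger and Colding \cite[Appendix~1]{ChC} says that a complete metric space whose small balls are uniformly close to Euclidean balls has bi-H\"older charts with exponent close to $1$.

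We show that for many Carnot groups the opposite happens: a H\"older homeomorphism with large enough exponent is automatically smooth. Let $X$ be the quaternionic hyperbolic space of real dimension $4n+4$, $n\ge1$, or the Cayley hyperbolic plane. Then $\partial X=G\cup\{\infty\}$, where $G$ is a quaternionic or the octonionic Heisenberg group, of Hausdorff dimension $Q=4n+6$ or $Q=22$. A \emph{M\"obius transformation} is the boundary map of an isometry of $X$.

\begin{thm}\label{thm:main}
Let $G$ be a quaternionic or the octonionic Heisenberg group, let $M$ have constant tangent $G$, and let $\alpha>1-1/Q$. Every injective, locally $\alpha$--H\"older map $f\from M\to G$ is a smooth contact embedding. In particular, $M$ is flat. If $M$ is a connected open subset of $G$, then $f$ is the restriction of a M\"obius transformation.

The same holds if $f$ is injective and only \emph{$\alpha$--H\"older in the mean}, meaning that $f$ is continuous and, for every compact $K\subset M$,
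\begin{equation}\label{eq:mean}
\int_K \bigl(\diam f(B(x,r))\bigr)^Q\,dx=O(r^{\alpha Q})\qquad\text{as }r\to0.
\end{equation}
\end{thm}

Quasisymmetric maps satisfy \eqref{eq:mean} with $\alpha=1$, so Theorem~\ref{thm:main} contains Pansu's theorem \cite{Pansu} that quasisymmetric maps of these groups are M\"obius. Pansu's proof starts from almost everywhere differentiability, as do the later rigidity theorems of Capogna--Cowling \cite{CapCow} and Kleiner--M\"uller--Xie \cite{KMX,KMXflag}. No differentiability theorem is available for H\"older maps, and we use none.

A generic perturbation of the $7$--dimensional quaternionic Heisenberg group has constant tangent and is nowhere flat. It is rectifiable by \cite{LDY}, but none of its open subsets admits an injective $\alpha$--H\"older map to the tangent with $\alpha>9/10$; see Section~\ref{sec:examples}.

The phenomenon does not depend on symmetry. For an $r$--dimensional subspace $\Sigma\subset\Lambda^2\R^n$, let $G_\Sigma$ be the Carnot group with Lie algebra $\R^n\oplus(\Lambda^2\R^n/\Sigma)$. Every step-two Carnot group has this form.

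\begin{thm}\label{thm:generic}
Let $n\ge 11$ and $2n-3\le r\le(\lfloor n/2\rfloor-1)(\lceil n/2\rceil-1)$. There is a nonempty Zariski open set $\mathcal U$ of $r$--dimensional subspaces of $\Lambda^2\R^n$ with the following property. Let $\Sigma,\Sigma'\in\mathcal U$ and let $f$ be a homeomorphism from an open subset of $G_{\Sigma'}$ to an open subset of $G_\Sigma$. If $f$ and $f^{-1}$ are locally $\alpha$--H\"older for some $\alpha>3/4$, then $f$ is a smooth contact diffeomorphism, and $G_{\Sigma'}\cong G_\Sigma$.
\end{thm}

The known obstructions to H\"older equivalence \cite{Gromov,PansuHolder} are numerical: they compare dimensions of submanifolds or weights of differential forms. Theorem~\ref{thm:generic} instead separates the members of a continuous family of groups with the same growth vector, and it does so with an exponent that is independent of the dimension.

Our third result concerns the hyperbolic space $X$. Fix $o\in X$ and write $|x|=d(o,x)$.

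\begin{thm}\label{thm:sbe}
Let $X$ be as above and let $L\ge1$. There are $\eps_0,A>0$, depending only on $X$ and $L$, with the following property. Let $0<\eps\le\eps_0$ and $C>0$, and suppose that $F\from X\to X$ satisfies
$$L^{-1}d(x,y)-\eps(|x|+|y|)-C\le d(Fx,Fy)\le L\,d(x,y)+\eps(|x|+|y|)+C$$
for all $x,y$. Then there are an isometry $g$ and a constant $C'$ such that $d(Fx,gx)\le A\eps|x|+C'$ for all $x$.

If the hypothesis holds for every $\eps>0$, with $C=C(\eps)$, then there is an isometry $g$ such that $d(Fx,gx)=o(|x|)$.
\end{thm}

The last statement applies to the sublinear bilipschitz equivalences of Cornulier \cite{Cornulier}. Their boundary maps, studied by Pallier \cite{Pallier}, are not quasisymmetric in general, so Pansu's theorem does not apply to them. They do satisfy \eqref{eq:mean}.

The proofs rest on one observation. In a suitable degree, the closed forms of largest weight on $G$ satisfy a hypoelliptic system. Closedness and weight are both preserved by maps with H\"older exponent close to $1$. The pullbacks of these forms, which are a priori only distributions, are therefore smooth, and the map can be read off from them.

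Several ingredients have earlier sources. Pulling back forms by H\"older maps goes back to Young \cite{Young} and Gromov \cite{Gromov}; see also \cite{Zust,HMS,Schikorra}. The filtration by weight, the homotopy in Lemma~\ref{lem:rumin}, and the study of the hypoellipticity of the resulting operators are due to Rumin \cite{Rumin}. For Sobolev maps, the closest analogue of Section~\ref{sec:pullback} is the pullback theorem of \cite{KMX}. Regularity by means of linear equations for pulled-back forms appears in Euclidean quasiconformal theory in \cite{DS,IM}.

\subsection{Outline of paper}
Section~\ref{sec:prelim} fixes notation and states three algebraic conditions. In Section~\ref{sec:pullback} we pull back closed forms by H\"older maps, and in Section~\ref{sec:recover} we recover the map from these pullbacks. Sections~\ref{sec:proof main}, \ref{sec:proof generic} and~\ref{sec:proof sbe} prove Theorems~\ref{thm:main}, \ref{thm:generic} and~\ref{thm:sbe}. In Section~\ref{sec:examples} we give examples and discuss the exponents, which we do not claim to be optimal.

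\section{Preliminaries: weights, frames, and hypoellipticity}\label{sec:prelim}

Throughout, $G$ and $G'$ are step-two Carnot groups with the same topological dimension $N$ and the same Hausdorff dimension $Q$, and $M$ has constant tangent $G'$. We identify $G$ with its Lie algebra $\g=V_1\oplus V_2$, so that
$$(x,z)(x',z')=(x+x',\,z+z'+\tfrac12[x,x']).$$
In these coordinates, left translations are affine maps. We write $f=(f_1,f_2)$ for a map to $G$.

Give $V_1^*$ weight $1$ and $V_2^*$ weight $2$. The differential $d_0$ on the left-invariant forms $\Lambda\g^*$ preserves weight. Let $H^k_w(\g)$ be the part of the cohomology of degree $k$ and weight $w$. By Poincar\'e duality, it is dual to $H^{N-k}_{Q-w}(\g)$. We fix an inner product with $V_1\perp V_2$ and represent cohomology classes by harmonic forms. If $\pi$ is the projection to the harmonic forms, there is a weight-preserving linear map $h$ of degree $-1$ with $d_0h+hd_0=1-\pi$. We use the same notation for $\g'$. We write $\xi_1,\xi_2,\dots$ for an orthonormal basis of $V_1^*$.

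Locally, $M$ has a frame $X_1,\dots,X_N$, adapted to the distribution, whose graded structure constants are those of $\g'$; see \cite[Section~3]{LDY}. On $G'$ itself we use the left-invariant frame. The dual coframe identifies forms on $M$ with functions to $\Lambda\g'^*$. We write $\omega_p$ for the component of $\omega$ of weight $p$, and $\wt\omega\ge p$ if the components of lower weight vanish. Then $d=d_0+d'$, where $d'$ raises weight by at least one.

For $0<\eps\le1$, define the pointwise norms
$$|\omega|_\eps=\sum_p\eps^p|\omega_p|,\qquad |\omega|_{\eps,m}=\sum_{|I|\le m}\eps^{\wt I}|X^I\omega|_\eps .$$
Here $X^I$ is a product of frame fields acting on the coefficients, and $\wt I$ is the sum of their weights. On compact sets, uniformly in $\eps$, we have $|d\omega|_{\eps,m}\lesssim|\omega|_{\eps,m+1}$. We also have
\begin{align}
|\omega\wedge\eta|&\lesssim\eps^{-Q}|\omega|_\eps|\eta|_\eps&&\text{if }\deg\omega+\deg\eta=N,\label{eq:pair}\\
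|\omega|_\rho&\le(\rho/\eps)^p|\omega|_\eps&&\text{if }\wt\omega\ge p\text{ and }\rho\le\eps.\label{eq:scale}
\end{align}

Now fix a degree $k$ and a weight $0<w<Q$, and set
$$\cW=H^k_w(\g),\qquad \cW'=H^k_w(\g'),\qquad \cC=\ker\bigl(V_1^*\otimes\cW\xrightarrow{\ \wedge\ }H^{k+1}_{w+1}(\g)\bigr).$$
For $y\in V_1$, let $\iota_y\from\cC\to\cW$ be contraction with $y$. For a function $u$ with values in $\cW'$, let
$$Du=\sum_j[\xi_j\wedge X_ju]\in H^{k+1}_{w+1}(\g'),$$
where the sum is over the horizontal fields of the frame. We will use two conditions on the source and one on the target.
\begin{itemize}
\item[(T)] $H^k_p(\g')=0$ for $p>w$, and $H^{k-1}_p(\g')=0$ for $p\ge w$.
\item[(E)] Every bounded smooth solution of $Du=0$ on $G'$ is constant.
\item[(S)] There is a nonzero $a_0\in\cW$ such that $a_0\in\iota_y(\cC)$ for all $y\in V_1\setminus\{0\}$.
\end{itemize}

We call a compactly supported smooth $(N-k)$--form $\eta$ on $M$ \emph{admissible} if $\wt\eta\ge Q-w$ and $\wt d\eta\ge Q-w+1$.

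\begin{lemma}\label{lem:rumin}
Assume \emph{(T)}. There are differential operators $\Pi$ and $P$ such that $1-\Pi=dP+Pd$ and $\Pi\eta$ is admissible for every compactly supported smooth $(N-k)$--form $\eta$. They do not lower weights, and $|\Pi\omega|_\eps+|P\omega|_\eps\lesssim|\omega|_{\eps,m}$ for some $m$, uniformly in $\eps$.
\end{lemma}
\begin{proof}
Let $S=1-dh-hd=\pi-(d'h+hd')$. This operator commutes with $d$. If $\wt\omega\ge p$ and there is no cohomology of weight $p$ in the degree of $\omega$, then $\wt S\omega\ge p+1$. Put $\Pi=S^Q$ and $P=h(1+S+\dots+S^{Q-1})$. By (T) and duality, $H^{N-k}(\g')$ has no weight below $Q-w$ and $H^{N-k+1}(\g')$ has no weight below $Q-w+1$. Hence $\Pi\eta$ and $d\Pi\eta=\Pi d\eta$ have the required weights. The bound holds because $d$ and $h$ satisfy such bounds.
\end{proof}

\begin{lemma}\label{lem:hypo}
Assume \emph{(E)}, and let $B$ be a smooth matrix-valued function on $M$. Every distribution $u$ with $Du=Bu$ is smooth.
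\end{lemma}
\begin{proof}
We use the Rockland theorem for filtered manifolds \cite{DH}: a differential operator between vector bundles is hypoelliptic if, at each point, its model operator on the tangent group is injective on the smooth vectors of every nontrivial irreducible unitary representation. The model operator of $D-B$ is $D$ on $G'$. Suppose that a smooth $\cW'$--valued vector $v$ of such a representation $\tau$ lies in its kernel. The matrix coefficients $x\mapsto\langle\tau(x)v,v'\rangle$ are bounded solutions of $Du=0$, so they are constant. Thus $v$ is fixed by $G'$, and $v=0$.
\end{proof}

\section{Pulling back forms by H\"older maps}\label{sec:pullback}

In this section and the next, $f\from M\to G$ is $\alpha$--H\"older in the mean, where $\alpha=1-\delta\le1$ and
\begin{equation}\label{eq:delta}
(w+1)\delta<1.
\end{equation}
We work in a relatively compact domain that carries a frame. The scales $\eps$ and $\rho$ are small negative powers of $2$.

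\subsection{Smooth approximations}
Choose a maximal $\eps$--separated set $\{x_i\}$ and a partition of unity $\{\phi_i\}$, with $\phi_i$ supported in $B(x_i,2\eps)$ and $|X^I\phi_i|\lesssim\eps^{-\wt I}$. Using the linear structure of $\g$, let
$$f_\eps=\sum_i\phi_i\,f(x_i),\qquad o_\eps(x)=\diam f(B(x,2\eps)).$$
Then $f_\eps\to f$ uniformly, and $\|o_\eps\|_{L^Q}\lesssim\eps^\alpha$.

Let $a$ be a smooth form on $G$ with $\wt a\ge p$, where $p\le Q$. If $a$ is closed, the linear homotopy from $f_{\eps/2}$ to $f_\eps$ gives a form $\kappa_\eps$ with $f_\eps^*a-f_{\eps/2}^*a=d\kappa_\eps$. We have
\begin{equation}\label{eq:basic}
|f_\eps^*a|_{\eps,m}\lesssim o_\eps^p,\qquad|\kappa_\eps|_\eps\lesssim o_\eps^p .
\end{equation}
Indeed, the construction commutes with left translations and dilations of $G$, since they are affine. To prove \eqref{eq:basic} at a point $x$ for a left-invariant form of weight $p$, we may therefore assume that $f(x)=0$ and $o_\eps(x)\le1$, and then it is immediate. A general form is a combination of left-invariant ones with smooth coefficients, and $o_\eps$ is bounded.

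Write $\|\eta\|_{\eps,p}$ for the norm of $|\eta|_\eps$ in $L^{Q/(Q-p)}$. By \eqref{eq:pair}, \eqref{eq:basic} and H\"older's inequality, every compactly supported form $\eta$ of complementary degree satisfies
\begin{equation}\label{eq:trivial}
\Bigl|\int f_\eps^*a\wedge\eta\Bigr|\lesssim\eps^{\alpha p-Q}\|\eta\|_{\eps,p}.
\end{equation}
In particular, if $\eta$ is fixed and $\wt\eta\ge Q-p+1$, then the integral is $O(\eps^{1-p\delta})$.

\subsection{The pullback of a closed form}
\begin{lemma}\label{lem:limit}
Let $a$ be a closed $k$--form on $G$ with $\wt a\ge w$, and let $\eta$ be admissible. The limit $\langle a,\eta\rangle=\lim_{\eps\to0}\int f_\eps^*a\wedge\eta$ exists, and
\begin{equation}\label{eq:error}
\Bigl|\langle a,\eta\rangle-\int f_\eps^*a\wedge\eta\Bigr|\lesssim\eps^{\alpha w-Q}\|d\eta\|_{\eps,w}.
\end{equation}
The limit is zero if $\wt\eta\ge Q-w+1$, or if $\eta=d\zeta$ with $\zeta$ compactly supported.
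\end{lemma}
\begin{proof}
Let $\rho\le\eps$. By Stokes' theorem and \eqref{eq:pair}, \eqref{eq:scale}, \eqref{eq:basic},
\begin{align*}
\Bigl|\int(f_\rho^*a-f_{\rho/2}^*a)\wedge\eta\Bigr|=\Bigl|\int\kappa_\rho\wedge d\eta\Bigr|
&\lesssim\rho^{\alpha w-Q}(\rho/\eps)^{Q-w+1}\|d\eta\|_{\eps,w}\\
&=(\rho/\eps)^{1-w\delta}\,\eps^{\alpha w-Q}\|d\eta\|_{\eps,w}.
\end{align*}
This is summable over $\rho$ by \eqref{eq:delta}. The last assertion follows from \eqref{eq:trivial} and from the fact that $f_\eps^*a$ is closed.
\end{proof}

\begin{prop}\label{prop:smooth}
Assume \emph{(E)}, and let $a$ be as in Lemma~\ref{lem:limit}. There is a unique smooth function $u_a$ with values in $\cW'$ such that $\langle a,\eta\rangle=\int u_a\wedge\eta$ for all admissible $\eta$. If $M$ is an open subset of $G'$, then $Du_a=0$.
\end{prop}
\begin{proof}
Every compactly supported smooth function with values in $H^{N-k}_{Q-w}(\g')$ is an admissible form. By \eqref{eq:trivial} and \eqref{eq:error} at one fixed scale, $\langle a,\cdot\rangle$ is a distribution on such functions. By duality it defines a $\cW'$--valued distribution $u_a$.

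If $\eta$ is any admissible form, then its component $\eta_0$ of weight $Q-w$ is $d_0$--closed. Hence $\eta-\pi\eta_0-d(h\eta_0)$ has weight at least $Q-w+1$. By Lemma~\ref{lem:limit},
$$\langle a,\eta\rangle=\langle a,\pi\eta_0\rangle=\int u_a\wedge\eta.$$

Let $e\in H^{N-k-1}_{Q-w-1}(\g')$ and $\psi\in C_c^\infty$. The form $d(\psi e)$ is admissible and exact, so
$$0=\int u_a\wedge\Bigl(\sum_j(X_j\psi)\,\xi_j\wedge e+\psi\,de\Bigr),$$
where the sum is over horizontal fields. Integrating by parts and letting $e$ vary, we get $Du_a=Bu_a$ for a smooth $B$. On $G'$ we have $de=0$ and the fields are divergence-free, so $B=0$. Lemma~\ref{lem:hypo} shows that $u_a$ is smooth.
\end{proof}

On an open set where $f$ is a smooth contact map, $u_a$ is the class of the weight $w$ component of $f^*a$. This follows by comparing $f_\eps$ with $f$ through a linear homotopy, as in Lemma~\ref{lem:limit}.

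\begin{lemma}\label{lem:product}
Assume \emph{(E)}. Let $a=\sum_ig_ia_i+a'$ be a closed $k$--form on $G$, where the $g_i$ are smooth functions, $a_i\in\cW$, and $\wt a'\ge w+1$. Then $u_a=\sum_i(g_i\circ f)\,u_{a_i}$.
\end{lemma}
\begin{proof}
Let $\eta$ be admissible. By \eqref{eq:trivial}, $\int f_\eps^*a'\wedge\eta=O(\eps^{1-(w+1)\delta})$. The form $\eta_\eps=(g_i\circ f_\eps)\eta$ is admissible, and $|d\eta_\eps|_\eps\lesssim\eps^{Q-w}(o_\eps+\eps)$. Thus $\|d\eta_\eps\|_{\eps,w}\lesssim\eps^{Q-w+\alpha}$, and \eqref{eq:error} gives
$$\int f_\eps^*(g_ia_i)\wedge\eta=\int f_\eps^*a_i\wedge\eta_\eps=\int u_{a_i}\wedge\eta_\eps+O(\eps^{1-(w+1)\delta}).$$
The right side tends to $\int(g_i\circ f)u_{a_i}\wedge\eta$, because $u_{a_i}$ is smooth and $f_\eps\to f$ uniformly.
\end{proof}

\subsection{The pullback does not vanish}
\begin{lemma}\label{lem:nonzero}
Assume \emph{(T)} and \emph{(E)}. Suppose that $f$ is injective and $Q\delta<1$, and let $a\in\cW\setminus\{0\}$. Then $u_a$ does not vanish identically on any nonempty open set.
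\end{lemma}
\begin{proof}
Suppose that $u_a=0$ on a connected open set $O$. Choose a nonzero $\psi\in C_c^\infty(O)$ with $\psi\ge0$, and $b\in H^{N-k}_{Q-w}(\g)$ with $a\wedge b=\vol$. Let $\eta_\eps=\psi f_\eps^*b$. Since $d\eta_\eps=d\psi\wedge f_\eps^*b$, we have $|d\eta_\eps|_{\eps,m}\lesssim\eps\,o_\eps^{Q-w}$. By Lemma~\ref{lem:rumin},
$$\|d\Pi\eta_\eps\|_{\eps,w}+\|Pd\eta_\eps\|_{\eps,w}\lesssim\eps^{1+\alpha(Q-w)}.$$
The form $\Pi\eta_\eps$ is admissible and supported in $O$, so $\langle a,\Pi\eta_\eps\rangle=0$. As $f_\eps^*a$ is closed, \eqref{eq:trivial} and \eqref{eq:error} give
\begin{equation}\label{eq:jacobian}
\int\psi\,f_\eps^*\vol=\int f_\eps^*a\wedge\Pi\eta_\eps+\int f_\eps^*a\wedge Pd\eta_\eps=O(\eps^{1-Q\delta}).
\end{equation}

We now compute the same limit by degree theory. Let $O_t=\{\psi>t\}$ and $\Delta_\eps(t,y)=\deg(f_\eps,O_t,y)$, so that
$$\int\psi\,f_\eps^*\vol=\int_0^\infty\int_G\Delta_\eps(t,y)\,dy\,dt.$$
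For a regular value $t$ of $\psi$, the integral $\int|\Delta_\eps-\Delta_{\eps/2}|\,dy$ is at most the volume, counted with multiplicity, swept out by $\partial O_t$ under the linear homotopy from $f_{\eps/2}$ to $f_\eps$. The bound on $\kappa_\eps$ in \eqref{eq:basic} holds pointwise along this homotopy. Applying it to $\vol$ and using the coarea formula, we find
$$\|\Delta_\eps-\Delta_{\eps/2}\|_{L^1(dy\,dt)}\lesssim\eps^{-Q}\int|d\psi|_\eps\,o_\eps^Q\lesssim\eps^{1-Q\delta}.$$
So $\Delta_\eps$ converges in $L^1$. If $y\notin f(\partial O_t)$, then $\Delta_\eps(t,y)\to\pm\mathbf 1_{f(O_t)}(y)$, and the sign is fixed because $f$ is injective and $O$ is connected. For each $y$, at most one $t$ has $y\in f(\partial O_t)$. Hence $\int\psi\,f_\eps^*\vol\to\pm\int_{f(O)}\psi\circ f^{-1}$. This is nonzero by invariance of domain, contradicting \eqref{eq:jacobian}.
\end{proof}

\section{Recovering the map}\label{sec:recover}

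Assume (E). Let $R(x)\from\cW\to\cW'$ be the linear map $a\mapsto u_a(x)$. It depends smoothly on $x$.

Let $c=\sum_i\xi_i\otimes a_i\in\cC$. Then $\sum_i\xi_i\wedge a_i=da'$ for a left-invariant form $a'$ of weight $w+1$. If $x_i$ is the linear coordinate on $V_1$ with $dx_i=\xi_i$, then the form $a_c=\sum_ix_ia_i-a'$ is closed. By Lemma~\ref{lem:product},
\begin{equation}\label{eq:key}
u_{a_c}(x)=R(x)\,\iota_{f_1(x)}c\qquad\text{for all }c\in\cC.
\end{equation}

\begin{prop}\label{prop:recover}
Assume \emph{(E)} and \emph{(S)}. On the open set $\Omega=\{u_{a_0}\ne0\}$, the map $f$ is smooth and sends horizontal vectors to horizontal vectors.
\end{prop}
\begin{proof}
For $x\in\Omega$, condition (S) shows that the linear map
$$V_1\to\operatorname{Hom}(\cC,\cW'),\qquad y\mapsto R(x)\circ\iota_y,$$
is injective. So \eqref{eq:key} is a linear system for $f_1(x)$ with smooth coefficients, full rank and smooth right side. Hence $f_1$ is smooth on $\Omega$.

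Let $\theta=dz-\frac12[x,dx]$, which has weight $2$. Apply \eqref{eq:trivial} to the components of $\theta$ and to $(N-1)$--forms of weight $Q-1$. For each horizontal field $X_j$ we get
$$X_j(f_\eps)_2-\tfrac12\bigl[(f_\eps)_1,X_j(f_\eps)_1\bigr]\to0$$
as distributions, since $2\delta<1$. On $\Omega$, the functions $X_j(f_\eps)_1$ are locally bounded and converge weakly to $X_jf_1$, while $(f_\eps)_1\to f_1$ uniformly. Therefore $X_jf_2=\frac12[f_1,X_jf_1]$ on $\Omega$. The horizontal fields and their brackets span the tangent bundle, so $f_2$ is smooth. The same equation says that $f$ preserves horizontality.
\end{proof}

An injective smooth map between manifolds of the same dimension is a local diffeomorphism on a dense open set, by the constant rank theorem. So if $f$ is injective, it is a contact diffeomorphism near each point of a dense open subset of $\Omega$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof main}

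Here $G'=G$ is a quaternionic or the octonionic Heisenberg group, with its standard inner product. We take
$$(k,w)=(2n+3,\,2n+6)\qquad\text{or}\qquad(k,w)=(10,16),$$
respectively. In the quaternionic case, $\cW$ consists of the forms $\theta_1\wedge\theta_2\wedge\theta_3\wedge\beta$, where the $\theta_i$ are a basis of $V_2^*$ and $\beta$ is a horizontal $2n$--form with $d\theta_i\wedge\beta=0$ for all $i$.

\subsection{Closed forms of top weight are harmonic}
\begin{lemma}\label{lem:rank one}
Conditions \emph{(T)}, \emph{(E)} and \emph{(S)} hold. Every solution of $Du=0$ on an open subset of $G$ is real analytic.
\end{lemma}
\begin{proof}
The algebra $\mathfrak k=\mathfrak{sp}(n)\oplus\mathfrak{sp}(1)$, respectively $\mathfrak{spin}(7)$, acts on $\g$ by skew derivations. Let $\m\subset\mathfrak k$ be $\mathfrak{sp}(n)$, respectively $\mathfrak{spin}(7)$. The $\mathfrak k$--weights of $\g_\C$ have multiplicity one. In the quaternionic case they are
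$$\pm e_i\pm t\ \text{ on }V_1,\qquad 0,\ \pm2t\ \text{ on }V_2,$$
and in the octonionic case they are
$$\tfrac12(\pm e_1\pm e_2\pm e_3)\ \text{ on }V_1,\qquad 0,\ \pm e_1,\ \pm e_2,\ \pm e_3\ \text{ on }V_2.$$
The weight spaces are root spaces of $C_{n+2}$ or $F_4$, so two weight vectors in $V_1$ have nonzero bracket exactly when their weights add to a weight of $V_2$.

Call a set $\Phi$ of $\mathfrak k$--weights \emph{special} if $\Phi$ and its complement span subalgebras, and the span of $\Phi$ is stable under the raising operators of $\mathfrak k$. Let $e_\Phi$ be the wedge product of the covectors dual to $\Phi$. Kostant's theorem \cite{Kostant} says that $H^*(\g_\C)$ is a direct sum of irreducible $\mathfrak k$--modules, one for each special set $\Phi$, with extreme vector $e_\Phi$. All $\mathfrak k$--modules are self-dual, so this summand has highest weight $\sum_{\mu\in\Phi}\mu$.

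Let $\ell(\mu)$ be the sum of the coefficients of the $e_i$ in $\mu$ in the quaternionic case, and the coefficient of $e_1$ in the octonionic case. The sets $\Phi_+=\{\ell>0\}$ and $\Phi_0=\{\ell\ge0\}$ are special.

\emph{Step 1: condition \emph{(T)}, and the module $\cW$.}
In the quaternionic case $N-k=Q-w=2n$. The weight of a form is at least its degree, so (T) holds by duality. A special set of $2n$ weights of $V_1$ spans an abelian subalgebra, so it involves only one of $e_i$ and $-e_i$ for each $i$. Being stable under raising, it equals $\Phi_+$.

In the octonionic case $N-k=5$ and $Q-w=6$. View the weights of $V_1$ as the vertices of a cube. The weight vectors of two distinct vertices commute only if the vertices are adjacent. So there is no cohomology of weight equal to the degree in degrees at least $3$, and (T) follows by duality. A special set of degree $5$ and weight $6$ consists of $e_1$ and four vertices, and any two non-adjacent ones among these must add to $e_1$. A vertex with $\ell<0$ would be adjacent to the other three, and two of those would be non-adjacent with $\ell<0$. This is impossible, so again the set is $\Phi_+$.

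In both cases $H^{N-k}_{Q-w}(\g_\C)$ is irreducible. Hence so is its dual $\cW_\C$, which contains $e_{\Phi_0}$. Its highest weight is $2(e_1+\dots+e_n)$, respectively $3e_1$.

\emph{Step 2: the module $\cC$.}
The complexification of $V_1^*\otimes\cW$ has exactly two irreducible summands. Their highest weights are $(3,2,\dots,2)+t$ and $(2,\dots,2,1)+t$ in the quaternionic case, and $(\frac72,\frac12,\frac12)$ and $(\frac52,\frac12,\frac12)$ in the octonionic case. The product $\xi\wedge e_{\Phi_0}$ vanishes if $\xi$ is a factor of $e_{\Phi_0}$. It is nonzero in cohomology if $\xi$ is dual to $-e_n+t$, respectively to $\frac12(-e_1+e_2+e_3)$, since adding this weight to $\Phi_0$ gives a special set. Thus $\cC$ is one of the two summands, and $\cC^\perp$ is the other.

Let $\{E_\nu\}$ be an orthonormal basis of $\m$ for an invariant inner product, and let $T=\sum_\nu E_\nu\otimes E_\nu$ act on $V_1^*\otimes\cW$. This operator is symmetric, nonzero and traceless, and it commutes with $\mathfrak k$. It therefore acts on $\cC$ and $\cC^\perp$ by scalars $b_0$ and $b_1$, and both are nonzero.

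\emph{Step 3: condition \emph{(S)}.}
Let $y\ne0$, and identify $V_1$ with $V_1^*$. If $v\in\cW$ is orthogonal to $\iota_y(\cC)$, then $y\otimes v\in\cC^\perp$. Since the $E_\nu$ are skew,
$$b_1|y\otimes v|^2=\sum_\nu\langle E_\nu y,y\rangle\langle E_\nu v,v\rangle=0.$$
So $v=0$, and $\iota_y$ is onto. Any nonzero $a_0$ satisfies (S).

\emph{Step 4: condition \emph{(E)}.}
The equation $Du=0$ says that $\sum_j\xi_j\otimes X_ju$ takes values in $\cC$. Applying $T$ gives
$$b_0X_iu=\sum_{\nu,j}(E_\nu)_{ij}\,E_\nu X_ju.$$
Apply $X_i$ and sum over $i$. We get
$$b_0\sum_iX_i^2u=\tfrac12\sum_\nu E_\nu\sum_{i,j}(E_\nu)_{ij}[X_i,X_j]u.$$
The right side vanishes. Indeed, the bracket $\Lambda^2V_1\to V_2$ is $\m$--equivariant and $V_2$ contains no copy of the adjoint representation of $\m$, so the bracket kills $\m\subset\Lambda^2V_1$. Thus the components of $u$ are harmonic for the sub-Laplacian. Bounded harmonic functions on a Carnot group are constant. Harmonic functions on $G$ are real analytic, because Kaplan's explicit fundamental solution \cite{Kaplan} is analytic away from the origin.
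\end{proof}

\subsection{From a dense open set to all of $M$}
We use two facts from the theory of parabolic geometries \cite{Yamaguchi}, \cite[Section~4.3]{CS}.
\begin{enumerate}
\item A smooth contact diffeomorphism between connected open subsets of $G$ is the restriction of a M\"obius transformation.
\item A manifold with constant tangent $G$ carries a canonical smooth Cartan connection. Its curvature vanishes on an open set if and only if that open set is flat.
\end{enumerate}

Let $f$ be injective and $\alpha$--H\"older in the mean, with $1-1/Q<\alpha\le1$. Since $w+1\le Q$, condition \eqref{eq:delta} holds. By Lemma~\ref{lem:nonzero} and Proposition~\ref{prop:recover}, $f$ is a contact diffeomorphism near each point of a dense open set. The curvature of $M$ vanishes on this set, hence everywhere, so $M$ is flat.

It remains to treat the case that $M$ is a connected open subset of $G$, which we may take to be relatively compact in the domain of $f$. By (1), $f$ agrees with a M\"obius transformation $g$ on some ball. The map $g$ is real analytic on $M^*=M\setminus\{g^{-1}(\infty)\}$, which is connected. The functions $R$ and $u_{a_c}$ are analytic on $M$. By \eqref{eq:key}, the identity $u_{a_c}=R\,\iota_{g_1}c$ holds on the ball, so it holds on $M^*$. Using \eqref{eq:key} again,
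$$R(x)\circ\iota_{f_1(x)-g_1(x)}=0\qquad\text{on }M^*.$$
By (S), $f_1=g_1$ on the dense set where $u_{a_0}\ne0$, and so $f_1=g_1$ on $M^*$ by continuity. The second half of the proof of Proposition~\ref{prop:recover} uses only the smoothness of $f_1$. It shows that $X_jf_2=X_jg_2$ on $M^*$ for all horizontal $X_j$. Thus $f=g$ on $M^*$. Finally, $f$ is continuous on $M$, so $g^{-1}(\infty)\notin M$. \qed

\section{Proof of Theorem~\ref{thm:generic}}\label{sec:proof generic}

We take $(k,w)=(2,3)$ and write $V=\R^n$. For $\g=V\oplus\Lambda^2V/\Sigma$, choose a basis $\theta_l$ of $V_2^*$ and put $\omega_l=d\theta_l$. The $\omega_l$ form a basis of $\Sigma^\perp\subset\Lambda^2V^*$. It follows that $d_0$ is injective on $\Lambda^2V_2^*$, so $H^2_4(\g)=0$. Since $H^1(\g)=V^*$, condition (T) holds. There are no exact $2$--forms of weight $3$, so $\cW$ consists of the forms $\sum_l\theta_l\wedge\beta_l$ with $\beta_l\in V^*$ and $\sum_l\omega_l\wedge\beta_l=0$.

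\subsection{Generic groups satisfy (E) and (S)}
\begin{lemma}\label{lem:generic E}
Let $r\ge2n-3$. For $\Sigma$ in a nonempty Zariski open set, every smooth solution of $Du=0$ on a connected open subset of $G_\Sigma$ is a polynomial. In particular, \emph{(E)} holds.
\end{lemma}
\begin{proof}
The decomposable $2$--forms make up a projective variety of dimension $2n-4$. For generic $\Sigma$, therefore, $\Sigma^\perp_\C$ contains no nonzero decomposable form.

Let $0\ne\xi\in V^*_\C$ and $v=\sum_l\theta_l\wedge\beta_l\in\cW_\C$, and suppose that $\xi\wedge v$ is exact. Then each $\xi\wedge\beta_l$ lies in $\Sigma^\perp_\C$, so it is zero and $\beta_l=c_l\xi$. Since $v$ is closed, $\xi\wedge\sum_lc_l\omega_l=0$. So $\sum_lc_l\omega_l$ is decomposable, hence zero, and $v=0$. Thus the symbol of $D$ is injective at every nonzero complex horizontal covector.

Let $\mathcal M$ be the quotient of $U(\g_\C)\otimes\cW^*$ by the left submodule generated by the components of $D$. It is a graded module. By the previous paragraph and the Nullstellensatz, $\mathcal M/V_2\mathcal M$ is finite-dimensional. So $\mathcal M$ is finitely generated over the central polynomial ring $\operatorname{Sym}(V_2)_\C$. Its fiber at a point $\lambda\in(V_2)_\C^*$ is a finite-dimensional representation of $\g$ on which $V_2$ acts by the scalars $\lambda$. Commutators have trace zero, so the fiber vanishes unless $\lambda=0$. Hence $\mathcal M$ is finite-dimensional. This means that all left-invariant operators of sufficiently large homogeneous degree annihilate the solutions of $Du=0$, so the solutions are polynomials.
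\end{proof}

Let $\mathfrak l=\bigoplus_j\mathfrak l_j$ be the free Lie algebra on $V$ modulo the ideal generated by $\Sigma$. Then $\g=\mathfrak l_1\oplus\mathfrak l_2$. For $\varphi\in\mathfrak l_3^*$, the form $a_\varphi=d\varphi$ lies in $\mathfrak l_1^*\wedge\mathfrak l_2^*$. It is thus an element of $\cW$, and it is nonzero if $\varphi\ne0$.

\begin{lemma}\label{lem:generic S}
Let $r\le(\lfloor n/2\rfloor-1)(\lceil n/2\rceil-1)$. For $\Sigma$ in a nonempty Zariski open set, we have $\mathfrak l_3\ne0$, and \emph{(S)} holds with $a_0=a_\varphi$ for every nonzero $\varphi\in\mathfrak l_3^*$.
\end{lemma}
\begin{proof}
We have $\dim\mathfrak l_3\ge(n^3-n)/3-nr>0$. Let $\chi\in\mathfrak l_4^*$. Then
$$d\chi=-\sum_i\xi_i\wedge(\chi\circ\ad X_i)+\gamma,\qquad\gamma\in\Lambda^2\mathfrak l_2^*.$$
The equation $d^2\chi=0$ shows that $c=\sum_i\xi_i\otimes a_{\chi\circ\ad X_i}$ lies in $\cC$, and $\iota_yc=a_{\chi\circ\ad y}$. It therefore suffices to prove that, for generic $\Sigma$,
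\begin{equation}\label{eq:ad}
\ad y\from(\mathfrak l_3)_\C\to(\mathfrak l_4)_\C\ \text{ is injective for every }y\in V_\C\setminus\{0\}.
\end{equation}

Write $V=V'\oplus V''$, with summands of dimensions $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$. By the bound on $r$ and the dimension of the Segre variety, there is an $r$--dimensional subspace $\Sigma_0\subset V'\otimes V''\subset\Lambda^2V$ whose complexification contains no tensor of rank one. We check \eqref{eq:ad} for $\Sigma_0$.

The set of $y$ for which injectivity fails is closed in projective space and invariant under rescaling $V'$. If it is nonempty, it meets $V'_\C$ or $V''_\C$. By symmetry, suppose that $y\in V'_\C$. Choose ordered bases of $V'_\C$ and $V''_\C$, with every letter of $V'$ greater than every letter of $V''$, and with $y$ the smallest letter of $V'$. In the free associative algebra with the degree-lexicographic order, an echelon basis of $\Sigma_0$ has $r$ distinct leading words of the form $x'x''$. None of them begins with $y$, since the corresponding relation would have rank one. These words do not overlap. By the diamond lemma, the words that contain none of them form a basis of $U(\mathfrak l_\C)$. Multiplying such a word by $y$ on either side gives another such word. So an element of degree $3$ that commutes with $y$ is a multiple of $y^3$. Since $y^3\notin\mathfrak l_\C$, this proves \eqref{eq:ad} for $\Sigma_0$.

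The same basis shows that $U(\mathfrak l)$ has Hilbert series $(1-nt+rt^2)^{-1}$ for $\Sigma_0$. As $r\le n^2/4$, this is coefficientwise the smallest possible series, by the Golod--Shafarevich inequality; see \cite{PP}. By semicontinuity and the Poincar\'e--Birkhoff--Witt theorem, $\mathfrak l_3$ and $\mathfrak l_4$ form vector bundles over a Zariski neighborhood of $\Sigma_0$. There, \eqref{eq:ad} is a Zariski open condition, because projective space is complete.
\end{proof}

Let $\mathcal U$ be the intersection of the open sets in these two lemmas. Let $G=G_\Sigma$, $G'=G_{\Sigma'}$ and $f$ be as in Theorem~\ref{thm:generic}, with $\alpha\le1$. We may assume that the domain of $f$ is connected and relatively compact in a larger domain. Condition \eqref{eq:delta} holds because $\alpha>3/4$. Fix a nonzero $\varphi\in\mathfrak l_3^*$ and let $a_0=a_\varphi$.

\subsection{The pullback does not vanish}
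The exponent is too small for Lemma~\ref{lem:nonzero}, so we use $f^{-1}$ instead. Suppose that $u_{a_0}=0$ on an open set $O$ that is convex in exponential coordinates. Let $\lambda$ be a polynomial primitive of $a_0$. We use Young's integral \cite{Young}: $\oint_\gamma\lambda$ is defined for closed curves $\gamma$ that are $\beta$--H\"older with $\beta>1/2$, and it is continuous under uniform convergence with bounded $\beta$--H\"older norm.

Let $\sigma$ be a closed horizontal Lipschitz curve in $O$, and let $\Gamma\subset O$ be a cone over it. Let $\psi$ be a smooth probability density supported near the identity of $G'$. Define a smooth, compactly supported $(N-2)$--form $\eta$ on $O$ by
$$\int\omega\wedge\eta=\int\psi(g)\int_{g\Gamma}\omega\;dg\qquad\text{for all $2$--forms }\omega.$$
The curves $g\sigma$ are horizontal, so $\wt d\eta\ge Q-1$. By Lemma~\ref{lem:rumin} and \eqref{eq:trivial},
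$$\int f_\eps^*a_0\wedge\eta=\int f_\eps^*a_0\wedge\Pi\eta+\int f_\eps^*a_0\wedge Pd\eta\longrightarrow\langle a_0,\Pi\eta\rangle=0.$$
The left side equals $\int\psi(g)\oint_{f_\eps\circ g\sigma}\lambda\,dg$. The curves $f_\eps\circ g\sigma$ are uniformly $\alpha$--H\"older in the Euclidean metric of $\g$. Letting $\eps\to0$, and then letting $\psi$ concentrate at the identity, we obtain $\oint_{f\circ\sigma}\lambda=0$.

Now let $\gamma$ be a closed horizontal Lipschitz curve in $f(O)$. The curve $f^{-1}\circ\gamma$ is $\alpha$--H\"older. Its piecewise geodesic interpolations $\sigma_j$ are closed, horizontal and uniformly $\alpha$--H\"older, and they converge to it uniformly. So $f\circ\sigma_j\to\gamma$ with bounded $\alpha^2$--H\"older norm. Since $\alpha^2>1/2$, we get $\oint_\gamma\lambda=0$.

On the other hand, lift $\gamma$ horizontally to the group with Lie algebra $\mathfrak l_1\oplus\mathfrak l_2\oplus\mathfrak l_3$. The endpoints of the lift differ by $\exp(v)$ for some $v\in\mathfrak l_3$. The form $\varphi-\lambda$ is closed on this group and $\varphi$ vanishes on horizontal vectors, so $\oint_\gamma\lambda=-\varphi(v)$. By Chow's theorem, every small $v$ arises from a short loop. This contradicts $\varphi\ne0$.

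Thus $\{u_{a_0}\ne0\}$ is dense. By Proposition~\ref{prop:recover}, $f$ is a smooth contact diffeomorphism on some ball $O$. Its differential induces an isomorphism $\g'\cong\g$. In particular, $\dim\cW=\dim\cW'$.

\subsection{Smoothness everywhere}
Let $v\in\cW'$, viewed as a closed left-invariant form on $G'$. The form $a=(f^{-1})^*v$ on $f(O)$ is closed and has weight at least $3$. Its component of weight $3$ takes values in $\cW$ and solves the equation $Du=0$ of the group $G$, so it is a polynomial $p$ by Lemma~\ref{lem:generic E}. Its component of weight $4$ is determined by the derivatives of $p$, since $d_0$ is injective on $\Lambda^2V_2^*$. So $a$ extends to a closed polynomial form on all of $G$.

The function $u_a$ is a polynomial, by Proposition~\ref{prop:smooth} and Lemma~\ref{lem:generic E}. It equals $v$ on $O$, hence everywhere. By Lemma~\ref{lem:product}, $R(x)\,p(f(x))=v$ for every $x$. Since $v$ was arbitrary, $R(x)$ is onto, and therefore invertible. So $u_{a_0}$ vanishes nowhere, and $f$ is smooth and preserves horizontality by Proposition~\ref{prop:recover}. The same applies to $f^{-1}$. \qed

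\section{Proof of Theorem~\ref{thm:sbe}}\label{sec:proof sbe}

Normalize $X$ to have curvature in $[-4,-1]$, and let $(\cdot|\cdot)$ be the Gromov product at $o$. On $\partial X$, the quantity $e^{-(\xi|\eta)}$ is comparable to a Carnot--Carath\'eodory metric. This metric is Ahlfors $Q$--regular and locally bilipschitz to that of $G$. Constants in $O(\cdot)$ depend only on $X$ and $L$, while $C'$ may depend on $F$ and may change from line to line. We take $\eps_0$ small, and we may assume that $F(o)=o$.

Let $e(T)=\eps T+C+1$. On $B(o,T)$, the map $F$ is a quasi-isometric embedding with multiplicative constant $L$ and additive constant $O(e(T))$. The Morse lemma is linear in the additive constant \cite{GS}. So the image of a geodesic segment in $B(o,T)$ lies within Hausdorff distance $O(e(T))$ of the geodesic with the same endpoints. For $x,y\in B(o,T)$ and $p\in[o,x]$, it follows that
\begin{align}
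|Fx|&\ge|Fp|+d(p,x)/L-O(e(T)),\label{eq:mono}\\
(Fx|Fy)&=|Fp|+O(e(T))\qquad\text{if }|p|=(x|y).\label{eq:center}
\end{align}

Let $\gamma_\xi$ be the ray from $o$ to $\xi\in\partial X$, and put $\ell_\xi(t)=|F\gamma_\xi(t)|$. By \eqref{eq:center}, we have $(F\gamma_\xi(T)|F\gamma_\xi(T'))\ge T/2L$ when $T$ is large and $T\le T'\le2T$. Summing a geometric series in a visual metric, we see that $F\gamma_\xi(T)$ converges to a point $f(\xi)\in\partial X$, and that for large $T$,
\begin{equation}\label{eq:limit point}
(F\gamma_\xi(T)|f(\xi))\ge T/2L-O(1).
\end{equation}

Let $t=(\xi|\eta)<\infty$, and take $T=8L^2(t+T_0)$ with $T_0$ large in terms of $C$. By \eqref{eq:center}, the product $(F\gamma_\xi(T)|F\gamma_\eta(T))$ equals $\ell_\xi(t)+O(e(T))$, which is less than the bound in \eqref{eq:limit point}. Hence
\begin{equation}\label{eq:boundary}
\bigl|(f(\xi)|f(\eta))-\ell_\xi(t)\bigr|\le O(\eps t)+C'.
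\end{equation}
So $f$ is continuous and injective, and it is therefore a homeomorphism of the sphere $\partial X$.

Fix $\xi$ and $t\ge0$. By \eqref{eq:mono} and \eqref{eq:boundary},
\begin{align*}
(f(\xi)|f(\eta))&\ge\ell_\xi(t)-O(\eps t)-C'&&\text{if }(\xi|\eta)\ge t,\\
(f(\xi)|f(\eta))&\le\ell_\xi(t)+O(\eps t)+C'&&\text{if }(\xi|\eta)\le t.
\end{align*}
In the first line, the gain $((\xi|\eta)-t)/L$ from \eqref{eq:mono} absorbs the additional error $O(\eps((\xi|\eta)-t))$. Thus $f(B(\xi,r))$ lies between two concentric balls whose radii have ratio at most $C'r^{-O(\eps)}$. If $\mu$ denotes $Q$--dimensional Hausdorff measure, then by Fubini's theorem,
$$\int\bigl(\diam f(B(\xi,r))\bigr)^Qd\mu(\xi)\le C'r^{-O(\eps)}\int\mu\bigl(f(B(\xi,r))\bigr)\,d\mu(\xi)\le C'r^{Q-O(\eps)}.$$
For small $\eps_0$, this is \eqref{eq:mean} with $\alpha>1-1/Q$. After composing $f$ with a rotation about $o$ so that it fixes $\infty$, we may apply Theorem~\ref{thm:main}. It shows that $f$ is the boundary map of an isometry $g$.

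Since $g$ changes Gromov products by a bounded amount, \eqref{eq:boundary} gives $|\ell_\xi(t)-t|\le O(\eps t)+C'$. With $T=8L^2(t+T_0)$, the point $F\gamma_\xi(t)$ is within $O(e(T))$ of $[o,F\gamma_\xi(T)]$. By \eqref{eq:limit point}, it is then within $O(e(T))$ of the ray $\gamma_{g\xi}$. Therefore
$$d(F\gamma_\xi(t),g\gamma_\xi(t))\le O(\eps t)+C',$$
as claimed. The isometry $g$ is determined by $f$ and does not depend on $\eps$, which gives the last statement of the theorem. \qed

\section{Examples}\label{sec:examples}

\subsection{A rectifiable manifold without H\"older charts}
Let $G$ be the $7$--dimensional quaternionic Heisenberg group, so that $Q=10$. Its bracket is determined by a $3$--dimensional subspace of $\Lambda^2(\R^4)^*$ on which the wedge product is definite. Every such subspace is the space of self-dual forms of a conformal structure. Hence every rank-$4$ distribution on $\R^7$ that is $C^1$--close to that of $G$ has constant tangent $G$; see \cite[Chapter~7]{Montgomery}.

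The $j$--jets at a point of rank-$4$ distributions form a manifold of dimension $12\binom{j+7}{7}$. The jets of flat ones form a single orbit, of dimension at most $7\binom{j+8}{7}$. For large $j$ the codimension exceeds $7$. By transversality, a generic distribution near that of $G$ has no flat open subset.

Let $M$ be such a manifold, with a metric in the conformal class just described. All its tangent cones are isometric to $G$. Its balls of radius $r$ are $o(r)$--close to those of $G$ in the Gromov--Hausdorff distance, uniformly on compact sets \cite{Bellaiche}, and $M$ is countably $G$--rectifiable by \cite{LDY}. By Theorem~\ref{thm:main}, no open subset of $M$ admits an injective $\alpha$--H\"older map to $G$ with $\alpha>9/10$. So the theorem of Cheeger and Colding fails when $\R^n$ is replaced by $G$, even for smooth manifolds.

\subsection{The range of exponents}
Every diffeomorphism between step-two manifolds is locally $\frac12$--H\"older. The threshold for rigidity therefore lies in $[\frac12,1-\frac1Q]$ for Theorem~\ref{thm:main} and in $[\frac12,\frac34]$ for Theorem~\ref{thm:generic}. We have not determined it. Wenger and Young \cite{WY} construct many $\alpha$--H\"older maps from low-dimensional Euclidean domains to the first Heisenberg group for every $\alpha<2/3$, which suggests that the lower bound can be raised.

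Some hypothesis on the group is necessary. The real Heisenberg groups have non-smooth bilipschitz homeomorphisms, and every contact manifold is flat by Darboux's theorem. Our method also leaves open the case of two non-flat manifolds, because it uses closed polynomial forms on the target.

\end{document}
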